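\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sA}{\mathsf{A}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{On the absence of type II blow up for equivariant wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study arbitrary smooth co--rotational wave maps from $\R^{1+3}$ to the three--sphere near a singularity at time $T$. We prove that a solution which concentrates at a scale $o(T-t)$ must concentrate, and converge to the equator map, faster than every power of $T-t$. For real--analytic data even this is impossible. Thus the type II blow up known in space dimensions $2$ and $d\geq 7$ has no analogue with polynomial rate, and no stable analogue, in dimension three. We assume no smallness, no a priori bound and no particular form of the solution. The proof combines a monotonicity formula in the radial direction with a unique continuation theorem for a nonlocal equation whose solutions take values in a logarithmic spiral.
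\end{abstract}

\maketitle

\section{Introduction}

A map $U:\R^{1+d}\to\mathbb S^d$ is a wave map if
$$\partial^\mu\partial_\mu U+(\partial^\mu U\cdot\partial_\mu U)U=0.$$
For $d\geq3$ this equation is energy supercritical, so the conservation of energy gives no control at small scales. We consider $d=3$ and co--rotational maps $U=(\frac xr\sin\psi,\cos\psi)$, where $r=|x|$ and $\psi=\psi(t,r)$. The equation becomes
\begin{equation}\label{eq:main}
\psi_{tt}-\psi_{rr}-\frac2r\psi_r+\frac{\sin2\psi}{r^2}=0 .
\end{equation}
It has the self--similar blow up solution $2\arctan\frac r{T-t}$, see \cite{Sh,TS}, which is the first member of a countable family \cite{Bi}. Donninger \cite{Do}, building on \cite{DSA}, proved that this solution is nonlinearly stable under a spectral condition, which was verified in \cite{CDX}. Stability is now known in all dimensions $d\geq3$, globally in space \cite{Gl}, and in the lightcone even without symmetry \cite{DM}.

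These results concern data close to a known solution. Their motivation is a statement about large data. On the basis of numerics, Bizo\'n, Chmaj and Tabor \cite{BCT} conjectured that the above solution describes generic blow up, and they suspected that every blow up is self--similar. There is an obvious competing scenario. Eq.~\eqref{eq:main} has a smooth static solution $\psi_*$, a harmonic map that tends to the equator $\psi=\frac\pi2$ as $r\to\infty$ \cite{JK}, and its dynamical role was left open in \cite{BCT}. One may imagine that
\begin{equation}\label{eq:ansatz}
\psi(t,r)\approx\psi_*(r/\lambda(t)),\qquad \lambda(t)=o(T-t).
\end{equation}
This is called type II blow up. For $d=2$ every equivariant singularity concentrates a harmonic map \cite{St}, and such singularities exist \cite{KST,RR}. For $d\geq7$, Ghoul, Ibrahim and Nguyen \cite{GIN} constructed smooth solutions of the form \eqref{eq:ansatz} for which $\lambda(t)$ behaves like a power of $T-t$.

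In the remaining dimensions the harmonic map oscillates around the equator. For parabolic equations this oscillation rules out type II blow up, by a theorem of Matano and Merle \cite{MM}; see \cite{Du} for the harmonic map heat flow. These proofs count intersections, a tool which is not available for wave equations. The Lyapunov functional by which Merle and Zaag \cite{MZ} determined the blow up rate for subconformal wave equations has no known counterpart for Eq.~\eqref{eq:main} either. Dodson and Lawrie \cite{DL} excluded blow up under an a priori bound on the critical Sobolev norm, but this norm diverges in the scenario \eqref{eq:ansatz}. In the present paper we treat type II blow up for Eq.~\eqref{eq:main} without any a priori assumption.

\subsection{The main result}
Let
$$\mc C_T:=\{(t,r):0\leq t<T,\ 0\leq r\leq T-t\}.$$
A solution $\psi$ in $\mc C_T$ is called smooth if $\psi(t,|x|)/|x|$ is a $C^\infty$ function of $(t,x)$. We measure concentration by
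$$K(t):=\sup_{0<r\leq T-t}\frac{|\psi(t,r)|}r\ \geq\ |\psi_r(t,0)|.$$
For a self--similar solution $(T-t)K(t)$ is constant. In this paper, \emph{type II blow up} means that
\begin{equation}\label{eq:II}
\lim_{t\to T-}(T-t)K(t)=\infty .
\end{equation}
This includes \eqref{eq:ansatz}, but it says nothing about the shape of the solution.

\begin{theorem}\label{thm:main}
Let $\psi$ be a smooth solution of Eq.~\eqref{eq:main} in $\mc C_T$. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $\liminf_{t\to T-}(T-t)K(t)<\infty$.
\item[(ii)] For every $N$ we have $(T-t)^NK(t)\to\infty$ as $t\to T-$, and
$$r\,|\cos\psi(t,r)|\leq C_N(T-t)^N\quad\text{in }\mc C_T.$$
\end{enumerate}
If the initial data are real--analytic near the point $r=T$, then \textup{(i)} holds.
\end{theorem}

We add some comments.
\begin{itemize}
\item Analytic data, however large, never lead to type II blow up. Since they are dense, type II blow up is never stable, not even in the $C^\infty$ topology.
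\item For smooth data the theorem excludes \eqref{eq:ansatz} with $\lambda(t)=(T-t)^{1+\gamma}$ or $\lambda(t)=(T-t)|\log(T-t)|^{-\gamma}$ for any $\gamma>0$. More generally, it excludes every rate $o(T-t)$ that is bounded below by a power of $T-t$ along some sequence of times. By \cite{GIN} this is false for $d\geq7$.
\item Analyticity is needed only at the base of the lightcone. For instance, smooth data that are constant for $r\geq R$ cannot produce type II blow up at a time $T>R$.
\item The theorem does not settle the conjecture of \cite{BCT}. Alternative (i) gives the self--similar bound along a sequence of times. We do not exclude intermittent solutions, for which the $\liminf$ is finite and the $\limsup$ is infinite (some authors call these type II as well), and we do not prove convergence to a self--similar profile. Nor do we claim that (ii) is empty for $C^\infty$ data.
\end{itemize}

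\subsection{Outline of the proof}
In Section \ref{sec:apriori} we show that every solution satisfies scale invariant bounds along outgoing light rays. Hence its rescalings are precompact. A monotonicity formula in $r$, which involves second derivatives and appears to be new, shows that each limit is almost constant on suitable small regions next to the axis. Under the assumption \eqref{eq:II} the constant cannot be a pole of the sphere. In Section \ref{sec:equator} we deduce that the solution converges to the equator in similarity coordinates.

Near the equator, and outside a small core, the solution behaves like $\frac\pi2+\Re(cA(t)r^{-\kappa})$, where
$$\kappa:=\tfrac12-i\nu,\qquad \nu:=\tfrac{\sqrt7}2,\qquad \kappa(1-\kappa)=2 .$$
The complex amplitude $A$ is subject to two conditions. First, at most times the core is close to a harmonic map, and this places $A$ near a logarithmic spiral. Second, regularity at the lightcone implies that the real part of a fractional integral of $A$ of complex order is as regular as the data, up to nonlinear errors. By the first condition, $A$ can decay only by rotating in one direction. By the second, its Fourier transform is larger on the frequencies that rotate in the opposite direction. In Section \ref{sec:reduced} we turn this conflict into a proof, by compactness for smooth data and by a Carleman type estimate for analytic data.

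Several classical devices are used. The formulation in terms of averages along outgoing rays follows Christodoulou \cite{Ch}, and the quantity $N$ in Section \ref{sec:reg} is a characteristic version of the variable $r\varphi_r+2\varphi$ from \cite{Do}. We also use sideways energy estimates, Riemann's method, point selection, De Giorgi iteration and P\'olya peaks.

\subsection{Notations and conventions}
The solution $\psi$ is fixed, and by scaling we assume $T>1$. The positive constants $C$ and $c$, and those implicit in $\lesssim$ and $\simeq$, may depend on $\psi$ but never on the scale or location under consideration. The coefficient of $z^k$ in a formal power series $F$ is denoted by $[F]_k$. The Fourier transform is unitary, and $M(D)$ is the Fourier multiplier with symbol $M$.

\section{A priori estimates for large solutions}\label{sec:apriori}

\subsection{First order formulation}
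We set $s=T-t$, $a=s+r$, $b=s-r$ and
$$D_+:=r(\partial_r+\partial_t)=-(a-b)\partial_b,\qquad D_-:=r(\partial_r-\partial_t)=(a-b)\partial_a .$$
The lines $a=\mathrm{const}$ are the outgoing rays, and on them $D_+=r\frac d{dr}$. The lines $b=\mathrm{const}$ are the incoming rays, and on them $D_-=r\frac d{dr}$. We regard functions as depending on $(a,b)$, $(a,r)$ or $(s,r)$, as convenient. Put
\begin{gather*}
P=D_+\psi,\quad Q=D_-\psi,\quad v=r\psi,\quad p=P+\psi=-2v_b,\quad q=Q+\psi=2v_a,\\
w=r\psi_t=\tfrac12(p-q),\quad y=rp_t .
\end{gather*}
Then Eq.~\eqref{eq:main} yields
\begin{equation}\label{eq:sys}
D_-p=D_+q=\sin2\psi,\quad D_+p=\sin2\psi+2y,\quad D_+w=y,\quad D_-y=y+2w\cos2\psi .
\end{equation}
Whenever we subtract a constant from $\psi$, we form $v,p,q$ from the shifted function. This does not affect the left--hand sides in \eqref{eq:sys}.

The energy on an outgoing ray is
$$E(a,b):=\int_b^a\left(\tfrac12P^2+\sin^2\psi\right)(a,b')\,db'.$$
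Since $D_-(\frac12P^2+\sin^2\psi)=D_+(\frac12Q^2+\sin^2\psi)$, we have
\begin{equation}\label{eq:energy}
\tfrac12\int_{a_1}^{a_2}Q(a,b)^2da\leq E(a_2,b)-E(a_1,b),\qquad b<a_1<a_2 .
\end{equation}
Furthermore, $D_-y^2+2D_+w^2=2y^2+8yw\cos^2\psi$. Hence, for fixed $S>0$ and $s_0$,
\begin{equation}\label{eq:side}
Z(r)^2:=\int_{|s-s_0|\leq S+r}(y^2+2w^2)\,ds\quad\text{satisfies}\quad r\partial_rZ^2\geq-\min\{2,4\sup\cos^4\psi\}\,Z^2,
\end{equation}
where the supremum is taken over the interval of integration.

\subsection{Bounds along outgoing rays}

\begin{lemma}\label{lem:P}
We have $|P|\lesssim1$ in $\mc C_T$. Moreover, if $0<h\leq a-b$ and $a+h\leq T$, then
$$|\psi(a+h,b)-\psi(a,b)|\lesssim\left(\tfrac h{a-b}\right)^{1/2}.$$
\end{lemma}

\begin{proof}
The region $a\geq T$ is compact. Fix $S\in(0,T)$ and let $M<\infty$ be the maximum of $|P|$ for $S\leq a\leq T$. For such $a$ and $b<b'<a<a'\leq T$ we have
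$$|\psi(a',b)-\psi(a',b')|\leq M\log\frac{a'-b}{a'-b'}\leq M\frac{a-b}{a'-a}.$$
We integrate $p_a=\sin2\psi/(a-b)$ from $a=T$ along the incoming rays $b$ and $b'$ and subtract. This gives
$$|p(a,b)-p(a,b')|\leq C+\log\frac{a-b}{a-b'}+2\int_0^\infty\min\left\{1,\frac Mx\right\}\frac{dx}{1+x}.$$
Since $v$ vanishes on the axis, $\psi(a,b)$ is the mean value of $p(a,\cdot)$ over $(b,a)$. Averaging in $b'$ we obtain $M\leq C+2\log(1+M)$ with $C$ independent of $S$. This proves the first claim.

For the second, subtract the constant $\psi(a+h,b)$ from $\psi$. Then
$$-v(a,b)=v(a+h,a)+\tfrac12\int_b^a[p(a+h,b')-p(a,b')]\,db'.$$
Both terms are $O(h\log\frac{2(a-b)}h)$, because $|P|\lesssim1$ and $|D_-p|\leq1$.
\end{proof}

\begin{lemma}\label{lem:higher}
For each $k\geq1$ the function $\psi_k:=\frac1{k!}(a-b)^k\partial_b^k\psi$ is bounded in $\mc C_T$, and
$$\limsup_{a\to0}\sup_b|\psi_k(a,b)|\leq C^k.$$
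If the data are analytic near $r=T$, then $|\psi_k|\leq C^k$ for all $k\geq1$ and all $a\leq c$.
\end{lemma}

\begin{proof}
Define $p_k$ in the same way and let $\Psi=\sum_{k\geq0}\psi_kz^k$. With $\varrho=a-b$ we have
$$p_k=(k+1)(\psi_k-\psi_{k+1}),\qquad\partial_a(\varrho^{-k}p_k)=\varrho^{-k-1}\left[\frac{\sin2\Psi}{1-z}\right]_k .$$
Let $M_k=\sup|\psi_k|$ and $M=\sum_{k\geq1}M_kz^k$, and let $d_k$ be the supremum of $|p_k|$ at $t=0$. Integration along incoming rays gives
\begin{equation}\label{eq:rec}
M_{k+1}\leq d_k+M_k+\left[\frac{e^{2M}}{1-z}\right]_k,\qquad k\geq1 .
\end{equation}
By Lemma \ref{lem:P} and induction, all $M_k$ are finite. Put $d_0=M_1$ and $d=\sum d_kz^k$. Then $M$ is majorized by the solution of
$$\tilde M=z\left(d+\tilde M+\frac{e^{2\tilde M}}{1-z}\right),$$
which converges near $0$ whenever $d$ does, by the implicit function theorem. For analytic data we restrict all suprema to the rays $0\leq b\leq c$. Then $d$ converges by the Cauchy--Kovalevskaya theorem, and the last claim follows.

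For general data we integrate from a ray $a=S$ instead. The contribution of that ray carries the factor $(\frac{a-b}{S-b})^k\leq(a/S)^k$. Letting $a\to0$ and then $S\to0$, we see that the upper limits in the statement satisfy \eqref{eq:rec} with $d_k=0$.
\end{proof}

In particular, $y$ and $D_+P$ are bounded.

\begin{definition}
A \emph{rescaling} of $\psi$ is a function $\psi(s_0+\ell a,s_0+\ell b)-k\pi$ with $\ell>0$ and $k\in\Z$. A \emph{limit solution} is a limit of rescalings with $s_0,\ell\to0$, locally uniformly in $r>0$. If $s_0=0$, we call it a \emph{blow up limit}.
\end{definition}

By the two lemmas, every such sequence has a convergent subsequence for suitable $k$, and all $b$--derivatives converge as well. Limit solutions are real--analytic in $b$ and inherit the above bounds. They satisfy \eqref{eq:energy}, since $E$ converges by dominated convergence. Hence $q\in L^2_{\mathrm{loc}}$, the system \eqref{eq:sys} holds in distributions, and \eqref{eq:side} remains valid. Limits of rescalings of a limit solution are again limit solutions.

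\subsection{Static solutions}
With $\chi=\psi-\frac\pi2$ and ${}'=r\frac d{dr}$, static solutions satisfy the damped pendulum equation
\begin{equation}\label{eq:pend}
\chi''+\chi'+\sin2\chi=0 .
\end{equation}
We call a solution on $0<r<\infty$ \emph{admissible} if $\chi'$ is bounded. The following facts are standard, cf.~\cite{JK}.

\begin{lemma}\label{lem:static}
The admissible solutions are the constants in $\frac\pi2\Z$ and the functions $k\pi\pm\chi_*(r/\lambda)$, where $\chi_*(0)=-\frac\pi2$, $\chi_*(\infty)=0$ and $|\chi_*|<\frac\pi2$ for $r>0$. If a solution satisfies $|\chi'|\lesssim1$ on $[e^{-S},1]$, then its data at $r=1$ lie within $Ce^{-cS}$ of those of an admissible solution.
\end{lemma}

\begin{proof}
We have $(\frac12\chi'^2+\sin^2\chi)'=-\chi'^2$. The equilibria are hyperbolic: sinks at $\pi\Z$ and saddles at $\frac\pi2+\pi\Z$. A nonconstant admissible solution therefore leaves a saddle along its unstable manifold and falls into an adjacent sink.

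In the second claim the total dissipation on $[e^{-S},1]$ is bounded. Fix small neighborhoods of the equilibria. By compactness, each unit interval of $\log r$ on which the orbit is not contained in one of them dissipates a definite amount. Hence the orbit stays in one neighborhood for a time $\gtrsim S$. If this belongs to a sink, we are done. If it belongs to a saddle, the orbit is $O(e^{-cS})$--close to the unstable manifold when it exits, or at $r=1$ if it does not exit. After the exit, both orbits reach in bounded time a neighborhood of a sink on which the flow contracts.
\end{proof}

\subsection{A regularity criterion}\label{sec:reg}
The function $N:=D_+p+2p=(D_++2)(D_++1)\psi$ satisfies
\begin{equation}\label{eq:N}
D_-N-N=(2\cos2\psi-2)P+\sin2\psi-2\psi=O\big((|\psi|+|P|)^3\big).
\end{equation}

\begin{lemma}\label{lem:pole}
Let $\eta>0$ be small. A limit solution which is defined for all $b<a$ and satisfies $|\psi|+|P|\leq\eta$ for $r\geq1$ vanishes identically.
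\end{lemma}

\begin{proof}
Let $M(r)=\sup_a(|\psi|+|P|)$. Since $N$ is bounded for $r\geq1$, integration of \eqref{eq:N} from infinity, and then integration along outgoing rays from $r=1$, give
$$|N|\lesssim N_*(r):=r\int_r^\infty M(x)^3\frac{dx}{x^2},\qquad |p|\lesssim\frac1{r^2}\Big(1+\int_1^rxN_*dx\Big),\qquad M\lesssim\frac1r\Big(1+\int_1^rN_*dx\Big).$$
Thus $M\leq Cr^{-1}+C\eta^2\mc KM$ with a positive linear operator $\mc K$ that is bounded on $L^\infty$ and on $r^{-1/2}L^\infty$. Iteration yields $M\lesssim r^{-1/2}$. Inserting this, we obtain $M\lesssim r^{-1}$, $|N|\lesssim r^{-3}$ and $|p|\lesssim r^{-2}$.

Consequently $E(a,-\infty)=E(a,b)+O(r^{-1})$ is bounded and nondecreasing in $a$. We must show that its supremum is zero. After passing to a limit of translates with $a\to+\infty$, we may assume that it is constant. Then \eqref{eq:energy} shows that $q(\cdot,b)\to0$ in $L^2_{\mathrm{loc}}$ as $b\to-\infty$. Hence $v=v_\infty+O(r^{-1})$ with $v_\infty$ independent of $a$. Now $D_-p=2v_\infty r^{-1}+O(r^{-2})$ and $p=O(r^{-2})$ force $v_\infty=0$. It follows that $\psi$ is $O(r^{-2})$, and by \eqref{eq:sys} so are $q$, $w$ and $y$. The nondecreasing function $r^2Z(r)^2$ from \eqref{eq:side} therefore tends to $0$ at infinity. So $\psi$ is static, and $\psi=0$ by Lemma \ref{lem:static}.
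\end{proof}

\begin{proposition}\label{prop:reg}
There is an $\eta_1>0$ with the following property. If $0\leq b<a\leq\eta_1$ and $E(a,b)\leq\eta_1(a-b)$, then $K(T-s)\lesssim(a-b)^{-1}$ for some $s\in(b,a)$.
\end{proposition}

\begin{proof}
Rescale so that $(a,b)=(4,0)$. By \eqref{eq:energy}, $E(a,0)\leq4\eta_1$ for all $a\leq4$. For $a\in[1,4]$ let $\ell(a)$ be the largest $r\leq\frac12$ at which $|\sin\psi|+|P|\geq\eta/2$ on the ray $a$, and let $\ell(a)=0$ if there is none. Since $P$ and $D_+P$ are bounded, $\ell\lesssim\eta_1$.

We claim that $\ell=0$ on $[2,3]$ if $\eta_1$ is small. Otherwise, start at a point with $\ell>0$ and move, as long as possible, to a point within distance $\eta_1^{-1/2}\ell$ at which $\ell$ is more than twice as large. This terminates, after a total displacement $O(\eta_1^{1/2})$, at some $a_1$. Rescale around $s_0=a_1$ by $2\ell(a_1)$. Along a sequence of counterexamples with $\eta_1\to0$ we obtain a nonzero limit solution as in Lemma \ref{lem:pole}, which is impossible.

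Since $\psi=0$ on the axis, we conclude that $|\psi|+|P|\leq\eta$ for $2\leq b<a\leq3$. On this triangle let $\vartheta=\frac{a-b}{3-b}$, which increases along outgoing rays, and let $M=\sup\vartheta^{-1/2}(|\psi|+|P|)<\infty$. Integrating \eqref{eq:N} from $a=3$ we get $|N|\leq C\vartheta+C'\eta^2M\vartheta^{1/2}$ with an absolute constant $C'$. Integrating outward from the axis we obtain $M\lesssim1$. Repeating both steps gives $|\psi|\lesssim\vartheta$. So $|\psi|\lesssim r$ for $s=\frac52$ and $r\leq\frac12$. For larger $r$, Lemma \ref{lem:P} gives $|\psi|\lesssim1+\log2r\lesssim r$.
\end{proof}

\subsection{A monotonicity formula}
Let $u=r\psi_r$, $w_1=rw_t$ and $w_2=rw_r$. From Eq.~\eqref{eq:main} and the equation $w_{tt}-w_{rr}+2r^{-2}w\cos2\psi=0$ we obtain
\begin{align*}
r\partial_r\tfrac12(w_1^2+w_2^2)-r\partial_t(w_1w_2)&=w_1^2+w_2^2+2ww_2\cos2\psi,\\
r\partial_r\tfrac12w^2-r\partial_t(uw)&=w^2-uw_1,\\
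r\partial_r(\sin^2\psi-\tfrac12u^2)&=u^2-uw_1 .
\end{align*}
The right--hand sides add up to a sum of squares. With $\mc H=\frac12(w_1^2+w_2^2+w^2-u^2)+\sin^2\psi$,
\begin{equation}\label{eq:mono}
\partial_r\mc H-\partial_t(w_1w_2+uw)=\frac{\mc G}r,\qquad\mc G:=(w_1-u)^2+(w_2+w\cos2\psi)^2+w^2\sin^22\psi .
\end{equation}
We have no a priori bound for $\mc H$, because outgoing radiation may be rough. However, this roughness disappears if we rescale once more around a typical point.

\begin{proposition}\label{prop:const}
Let $\psi_\infty$ be a blow up limit and $J\subset(0,\infty)$ an open interval. Then there are rescalings of $\psi_\infty$, with centers in a compact subset of $J$ and scales tending to $0$, that converge to a constant in $\frac\pi2\Z$.
\end{proposition}

\begin{proof}
We may assume $\inf J>0$. Fix $b_1\in(0,\inf J)$. For $a\in J$ we have
$$q(a,b)=q_1(a)-\int_{b_1}^b\frac{\sin2\psi_\infty(a,b')}{a-b'}\,db',\qquad q_1\in L^2_{\mathrm{loc}}.$$
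Rescale around a Lebesgue point of $q_1$ and pass to a limit, which we denote by $\psi$ in this proof. By Lemma \ref{lem:P} and dominated convergence,
$$q(a+h,b)-q(a,b)=-\int_{-\infty}^b\left[\frac{\sin2\psi(a+h,b')}{a+h-b'}-\frac{\sin2\psi(a,b')}{a-b'}\right]db'.$$
Hence $q$, like $\psi$, has bounded oscillation for $0\leq h\leq a-b$. So has $Q=q-\psi=(a-b)\psi_a$, and it follows that $Q$ is bounded. The same formula now shows that $D_-q$ is bounded. Thus $u,w,w_1,w_2$ are bounded, and \eqref{eq:mono} holds in distributions. Integrating it, we find
$$\int_{-1}^1\int_0^1\mc G\,\frac{dr}r\,ds<\infty .$$
For fixed $j$, the average over $|s_0|\leq\frac12$ of $\ell^{-1}\int_{|s-s_0|<j\ell}\int_0^{j\ell}\mc G\frac{dr}rds$ tends to $0$ with $\ell$. So there are further rescalings whose limit satisfies $\mc G=0$. In the limit $\partial_t\sin^2\psi=0$, hence $w=0$, and then $u=w_1=0$. A diagonal argument finishes the proof.
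\end{proof}

\section{The solution near the equator}\label{sec:equator}

In this section $\chi$ denotes a rescaling of $\psi$ minus $\frac\pi2$, and $v=r\chi$. We set
$$n=2\chi-\sin2\chi,\qquad m=\min\{\chi^4,|\chi|\},$$
and, integrating along outgoing rays,
$$\Lambda_\rho(a):=\int_0^\rho m\,dr,\qquad A_\rho(a):=\int_0^\rho n\,r^{\kappa-1}dr .$$
One should think of $\Lambda_\rho$ as the size of the core. If $\Lambda_\rho\lesssim\rho$, then
\begin{equation}\label{eq:moment}
\int_0^\rho|n|\,r^{\vartheta-1}dr\lesssim\Lambda_\rho^\vartheta,\qquad\vartheta\in\{\tfrac12,\tfrac23\}.
\end{equation}
Indeed, for $r\leq\Lambda_\rho$ Lemma \ref{lem:P} gives $|\chi|\lesssim1+\log(\Lambda_\rho/r)$. For $r\geq\Lambda_\rho$ one uses $|n|\lesssim m^{3/4}+m$ and H\"older's inequality.

\subsection{The Riemann function}
The equation reads
\begin{equation}\label{eq:v}
v_{ab}=\frac{\sin2\chi}{2(a-b)},\qquad\text{that is,}\qquad\mc Lv:=v_{ab}-\frac{2v}{(a-b)^2}=-\frac n{2(a-b)} .
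\end{equation}
Let $\sR(X)={}_2F_1(\kappa,\bar\kappa;1;1-X)$. This function is holomorphic off $(-\infty,0]$, it solves $(X(X-1)\sR')'+2\sR=0$, and $\sR(1)=1$. For some $c_0\neq0$ we have
$$\sR(X)=\sR_0(X)+O(|X|^{-3/2}),\qquad\sR_0(X):=c_0X^{-\kappa}+\bar c_0X^{-\bar\kappa},$$
if $|X|\geq1$ and $\Re X>0$. On the triangle $\Delta=\{b_0<b<a<a_0\}$ we claim that
\begin{gather}
v(a_0,b_0)=\frac12\iint_\Delta\sR\left(\frac{(a-b_0)(a_0-b)}{(a-b)(a_0-b_0)}\right)\frac n{a-b}\,da\,db,\label{eq:R1}\\
\iint_\Delta\sR\left(\frac{a-b_0}{a-b}\right)\frac n{a-b}\,da\,db=\int_{b_0}^{a_0}\sR\left(\frac{a_0-b_0}{a_0-b}\right)p(a_0,b)\,db .\label{eq:R2}
\end{gather}
In both formulas the argument of $\sR$ is at least $1$, and the kernel $\mc R=\sR(\dots)$ satisfies $\mc L\mc R=0$. For \eqref{eq:R2} this is a direct computation, and for \eqref{eq:R1} it follows by a simultaneous M\"obius transformation of $a$ and $b$. We have $\mc R=1$ on $b=b_0$, and in \eqref{eq:R1} also on $a=a_0$. Now integrate $\mc R\mc Lv=\partial_a(\mc Rv_b)-\partial_b(\mc R_av)$. The axis does not contribute, since $\mc R$ and $r\mc R_a$ are bounded and tend to $0$ there.

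If $a_0-b_0\leq2\rho$ and $\Lambda_\rho\lesssim\rho$, then \eqref{eq:R1} and \eqref{eq:moment} give
\begin{equation}\label{eq:vbound}
|v(a_0,b_0)|\lesssim(a_0-b_0)^{1/2}\int_{b_0}^{a_0}\frac{\Lambda_\rho(a)^{1/2}\,da}{\sqrt{(a-b_0)(a_0-a)}} .
\end{equation}
Here $\rho$ may also depend on $a$, as long as $2\rho\geq a-b_0$.

\subsection{The spiral constraint}
The function $\sA:=r^\kappa(p-\kappa\chi)$ satisfies $|\sA|\simeq r^{1/2}(|p|+|\chi|)$ and, by \eqref{eq:sys},
\begin{equation}\label{eq:A}
D_+\sA=r^\kappa(n+2y),\qquad\partial_t\sA=r^{\kappa-1}(y-\kappa w).
\end{equation}
For the static solution $\chi_*$ we have $|D_+\sA|\lesssim\chi_*^2|\sA|$. Hence $\sA$ has a nonzero limit $A_*$ as $r\to\infty$, and $A_\infty=A_*$. For $\pm\chi_*(r/\lambda)$ the corresponding value is $\pm A_*\lambda^\kappa$. These values form the double spiral
$$\Sigma_0:=\{\pm A_*\lambda^\kappa:\lambda>0\}\cup\{0\}.$$

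\begin{lemma}\label{lem:ray}
On a fixed outgoing ray let $\Lambda=\Lambda_\rho$, $A=A_\rho$ and $Y=\int_0^\rho|y|r^{-1/2}dr$. Suppose that $\Lambda\leq\theta\rho$ and $Y\leq\theta\Lambda^{1/2}$ with $\theta$ sufficiently small. Then
$$|A|^2\simeq\Lambda,\qquad\dist(A,\Sigma_0)\lesssim\theta^c\Lambda^{1/2},$$
and $E(a,a-2r)\leq2\eta_1r$ for some $r\simeq\Lambda$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and let $\lambda>0$ be the largest $r\leq\rho$ with $|\chi|\geq\eta$. Since $P$ is bounded, $\lambda\lesssim\Lambda$. Put $\lambda'=\max\{\lambda,Y^2\}$. For $r\geq\lambda'$ we have $|D_+\sA|\leq C\eta^2|\sA|+2r^{1/2}|y|$, so Gronwall's inequality gives $|\chi|\lesssim(\lambda'/r)^{2/5}$. For $r\leq\lambda'$ we have $|\chi|\lesssim1+\log(\lambda'/r)$. Hence $\Lambda\lesssim\lambda'$, and therefore $\lambda'=\lambda\simeq\Lambda$. Rescale so that $\lambda=1$.

Along the ray, $\chi$ solves \eqref{eq:pend} with right--hand side $2y$. On $|\log r|\leq S$ it therefore differs in $C^1$ by $O(\theta e^{CS})$ from the solution of \eqref{eq:pend} with the same data at $r=1$. Choose $S=c\log\frac1\theta$ and apply Lemma \ref{lem:static}. After decreasing $c$, we find that $\chi$ and $P$ are approximated up to $O(\theta^c)$ on $[\theta^c,\theta^{-c}]$ by an admissible solution. Since $|\chi(1)|=\eta$, this solution is $\pm\chi_*(r/\lambda_1)$ with $\lambda_1\simeq1$. The above bounds control the remaining ranges of $r$, and we obtain $A=\pm A_*\lambda_1^\kappa+O(\theta^c)$. Finally, $E(a,a-2r)\lesssim r^3+\theta^c$ for $r\leq1$, which gives the last claim with a small fixed $r$.
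\end{proof}

Next, we show that Lemma \ref{lem:ray} applies to most rays. Let $\Omega_j=\{|a|\leq j,\ 0<r\leq2\}$.

\begin{proposition}\label{prop:local}
Suppose that $\epsilon>0$ is sufficiently small and
$$\iint_{\Omega_{12}}m\,da\,dr+\iint_{\Omega_{12}\cap\{r>1\}}(p^2+y^2)\,da\,dr\leq\epsilon^2 .$$
Then the following statements hold, with all norms taken over $|a|\leq1$.
\begin{enumerate}
\item[(a)] $\|\dist(A_1,\Sigma_0)\|_{L^2}\lesssim\epsilon^{1+c}$ and $\|\Lambda_1^{1/2}\|_{L^2}\lesssim\|A_1\|_{L^2}+\epsilon^{1+c}$.
\item[(b)] For each $h\in(0,1]$ we can write $A_1=A'+A''$ with $\|A'\|_{L^2}+h\|A''\|_{H^1}\lesssim\epsilon h^{1/2}+\epsilon^{7/6}$.
\item[(c)] Either $\|\Lambda_1\|_{L^1}\lesssim\epsilon^{13/6}$, or $E(a,a-2r)\leq2\eta_1r$ for some $|a|\leq1$ and $\epsilon^3\lesssim r\leq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:P}, $\Lambda_2\lesssim1$. Thus \eqref{eq:vbound} and Young's inequality give
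\begin{equation}\label{eq:chiL2}
\|\chi(\cdot,r)\|_{L^2(-8,12)}\lesssim\epsilon r^{-1/2},\qquad r\leq2 .
\end{equation}

We first bound the outgoing radiation. Let $G=\sin^2\chi$, and let $\varphi\geq0$ be smooth, equal to $1$ on $[-6,6]$ and supported in $[-7,7]$. From \eqref{eq:sys} we obtain
\begin{multline*}
\partial_a\left[\tfrac12\varphi(b)p^2-\varphi(a)G\right]+\partial_b\left[\tfrac12\varphi(a)q^2-\varphi(b)G\right]\\
=\frac{\varphi(a)-\varphi(b)}{a-b}\chi\sin2\chi-(\varphi'(a)+\varphi'(b))G .
\end{multline*}
The right--hand side equals $\varphi'(a)(\chi\sin2\chi-2G)+O(r\chi^2)=O(m+r\chi^2)$. The flux through the axis vanishes, since $p=q$ there. We integrate against $\min\{1,2-r\}$ over $r\leq2$ and get $\iint_{1<r<2}\varphi(a)q^2\lesssim\epsilon^2$. Hence $Z(r_0)\lesssim\epsilon$ for some $r_0\in[1,2]$, where $Z$ is as in \eqref{eq:side} with $s_0=0$ and $S=2$.

Now we move inward. As long as $Z(r)\lesssim\epsilon$, Sobolev's inequality, \eqref{eq:chiL2} and $\chi_t=w/r$ give
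\begin{equation}\label{eq:chisup}
|\chi|\lesssim\epsilon r^{-3/4},\qquad|s|\leq2+r .
\end{equation}
By \eqref{eq:side} and a continuity argument, both bounds persist down to $r=C\epsilon^{4/3}$. Below this radius we use that $rZ$ is nondecreasing and that $y$ is bounded. We arrive at
$$\|y(\cdot,r)\|_{L^2}\lesssim\min\{1,\epsilon+\epsilon^{7/3}r^{-1}\},\qquad\text{so}\qquad\int_0^r\|y(\cdot,x)\|_{L^2}\frac{dx}{\sqrt x}\lesssim\epsilon^{7/6}+\epsilon r^{1/2}.$$
Moreover, \eqref{eq:chiL2}, \eqref{eq:chisup} and Lemma \ref{lem:P} show that $\Lambda_1\lesssim\epsilon^{4/3}$ and
$$\|\Lambda_1-\Lambda_r\|_{L^1}\lesssim\epsilon^{5/2},\qquad\|A_1-A_r\|_{L^2}\lesssim\epsilon^{3/2},\qquad\epsilon\leq r\leq1 .$$
In view of \eqref{eq:A}, statement (b) follows with $A''=\sA(\cdot,\max\{h,\epsilon\})$.

Finally, take $\rho=\epsilon$ and $\theta=\epsilon^{1/12}$ in Lemma \ref{lem:ray}. The condition $\Lambda_\epsilon\leq\theta\rho$ holds on every ray. The rays with $Y>\theta\Lambda_\epsilon^{1/2}$ contribute at most $\theta^{-2}\|Y\|_{L^2}^2\lesssim\epsilon^{13/6}$ to $\int\Lambda_\epsilon\,da$, and by \eqref{eq:moment} also to $\int|A_\epsilon|^2da$. On all other rays the lemma applies. This proves (a). It also proves (c), where the second alternative occurs if $\Lambda_\epsilon\geq\epsilon^3$ on one of the latter rays.
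\end{proof}

\subsection{Convergence to the equator}

\begin{proposition}\label{prop:equator}
Assume \eqref{eq:II}. Then there is a $k\in\Z$ such that $\psi(a,az)\to\frac\pi2+k\pi$ as $a\to0$, locally uniformly in $z\in[0,1)$.
\end{proposition}

\begin{proof}
Let $\psi_\infty$ be a blow up limit. By \eqref{eq:II} and Proposition \ref{prop:reg}, the approximating rescalings eventually satisfy
\begin{equation}\label{eq:noreg}
E(a,b)>\eta_1(a-b)\quad\text{on any given compact subset of }\{0<b<a\}.
\end{equation}
Fix an interval $J$. By \eqref{eq:noreg}, the constant in Proposition \ref{prop:const} is not a multiple of $\pi$. So, after a fixed rescaling around a point of $J$, the function $\chi=\psi_\infty-\frac\pi2$ makes $I_0$ as small as we please, where
$$I_j:=\iint_{|a|\leq1+2^{5-j},\ r\leq2^{1-j}}m\,da\,dr .$$

Consider a copy of $\Omega_{16}$ at scale $2^{-j}$ inside this region, and suppose that after rescaling it to unit size $I:=\iint_{\Omega_{16}}m$ is small. Then \eqref{eq:vbound} and interpolation with Lemma \ref{lem:higher} along each ray give
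$$\iint_{\Omega_{12}\cap\{r>1\}}(p^2+y^2)\lesssim I^{0.99}.$$
If $I>0$, we apply Proposition \ref{prop:local}(c) to the approximating smooth solutions with $\epsilon^2\simeq I^{0.99}$. The second alternative is excluded by \eqref{eq:noreg}, so $\|\Lambda_1\|_{L^1}\lesssim I^{1.07}$ in the limit. By covering we get $I_{j+1}\leq C^{j+1}I_j^{1.07}$ as long as $4^jI_j$ is small. If $I_0$ is small enough, it follows that $I_j$ decays faster than exponentially.

Let $M(r)$ be the supremum of $|\chi(\cdot,r)|$ in the triangle $-1\leq b<a\leq1$. By Lemma \ref{lem:P}, $M(r)=O(r^N)$ for all $N$. On the other hand, \eqref{eq:R1} passes to the limit and gives $M(r)\lesssim\int_0^rM(x)\frac{dx}x$. Hence $M=0$. By analyticity in $b$, $\chi$ vanishes on each entire outgoing ray that meets the triangle.

Since $J$ was arbitrary, $\cos\psi_\infty$ vanishes on a dense set of rays. Thus every blow up limit is a constant in $\frac\pi2+\pi\Z$. The integer $k$ is the same for all small $a$ by continuity.
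\end{proof}

\section{The unique continuation theory}\label{sec:reduced}

From now on we assume \eqref{eq:II} and set $\chi=\psi-\frac\pi2-k\pi$ with $k$ from Proposition \ref{prop:equator}. For $0<a\leq1$ we define the scale invariant quantities
$$\alpha(a):=\left(\frac{\Lambda_{a/2}(a)}a\right)^{1/2},\qquad B(a):=c_0\left(\frac2a\right)^\kappa A_{a/2}(a),$$
and we put $\Sigma=c_0\Sigma_0$. We also regard $\alpha$ and $B$ as functions of $\tau=-\log a$, and all $L^2$ norms refer to $d\tau$. By Proposition \ref{prop:equator}, Lemma \ref{lem:P} and \eqref{eq:moment}, we have $\alpha\to0$ as $a\to0$ and $|B|\lesssim\alpha$. Note that $\alpha>0$, because $\chi\neq0$ on the axis. From \eqref{eq:vbound}, H\"older's inequality and $\alpha\lesssim1$ we obtain
\begin{equation}\label{eq:valpha}
\frac{|v(a,0)|}a\lesssim\int_0^1\frac{\alpha(az)}{\sqrt{1-z}}dz,\qquad\frac{|v(a,b)|}a\lesssim\left(\int_0^1\alpha(az)^2dz\right)^{1/4}.
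\end{equation}

\subsection{The reduced equation}
For $0<\delta\leq\frac1{100}$ let
$$U(a):=\sup_{0\leq b\leq(1-3\delta)a}(|\chi|+|p|+|y|).$$

\begin{lemma}\label{lem:cone}
Let $I=[\tau_0-\delta,\tau_0+\delta]$ and $I^*=[\tau_0-30\delta,\tau_0+30\delta]\subset[0,\infty)$. If $\|\alpha\|_{L^2(I^*)}+\|U\|_{L^2(I^*)}\leq\epsilon$, then, for $0<h\leq\delta$,
\begin{gather*}
\|\dist(B,\Sigma)\|_{L^2(I)}\leq\delta^{-C}\epsilon^{1+c},\qquad\|\alpha\|_{L^2(I)}\leq\delta^{-C}\left(\|B\|_{L^2(I)}+\epsilon^{1+c}\right),\\
\|B(\cdot+h)-B\|_{L^2(I)}\leq\delta^{-C}\left(\epsilon h^{1/2}+\epsilon^{1+c}\right).
\end{gather*}
\end{lemma}

\begin{proof}
Since $|B|\lesssim\alpha$, we may assume that $\epsilon$ is smaller than a large power of $\delta$. Rescale around $s_0=e^{-\tau_0}$ by $\ell=2\delta s_0$ and apply Proposition \ref{prop:local}(a) and (b). By its proof, (a) also holds on subintervals. The rescaling multiplies $A$ by $\ell^\kappa$, which preserves $\Sigma_0$. On the remaining parts $r\geq\ell$ of the rays we have $|\chi|\leq U$, and also $|\chi|\leq\delta^{-C}\epsilon^{1/2}$ by the H\"older bound of Lemma \ref{lem:P}. These parts contribute at most $\delta^{-C}\epsilon^{3/2}$ to the norms of $\alpha$ and $B$.
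\end{proof}

For $0<b<1$, Eq.~\eqref{eq:R2} can be written as
\begin{equation}\label{eq:red}
2\Re\int_b^1\left(1-\frac ba\right)^{-\kappa}B(a)\,da=H(b)-\int_b^1\mc E_a(b)\,da .
\end{equation}
Here $H(b)=\int_b^1\sR(\frac{1-b}{1-b'})p(1,b')db'$ is bounded on $[0,1)$ and smooth up to $b=0$. With $X=\frac{a-b}{a-b'}$ and $d\mathfrak n=\frac{n(a,b')}{a-b'}db'$, the error is
$$\mc E_a(b)=\int_b^a\sR(X)\,d\mathfrak n-\int_0^a\sR_0(X)\,d\mathfrak n .$$
Since $|1_{X\geq1}\sR-\sR_0|\lesssim X^{-2/3}$ for $X>0$, \eqref{eq:moment} gives
\begin{equation}\label{eq:E1}
|\mc E_a(b)|\lesssim\alpha(a)^{4/3}(1-b/a)^{-2/3},\qquad0\leq b<a .
\end{equation}
For $b<b_1:=(1-3\delta)a$ we can write
\begin{equation}\label{eq:E2}
\mc E_a(b)=\int_{b_1}^a(\sR-\sR_0)(X)\,d\mathfrak n+\int_b^{b_1}\sR(X)\,d\mathfrak n-\int_0^{b_1}\sR_0(X)\,d\mathfrak n .
\end{equation}
Take $\delta=\frac1{100}$ for the moment. On $[0,1-3\delta]$ the function $z\mapsto\chi(a,az)$ is $O(\alpha^{1/2})$ in $L^4$. By Lemma \ref{lem:higher} and interpolation, it is $O(\alpha^{4/9})$ in every $C^k$. As $n$ is cubic, \eqref{eq:E2} yields
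\begin{equation}\label{eq:E3}
a^k|\partial_b^k\mc E_a(b)|\leq C_k\alpha(a)^{4/3},\qquad0\leq b\leq a/2 .
\end{equation}

The integral operator in \eqref{eq:red} is a Mellin multiplier: for $\Re\zeta>1$,
\begin{equation}\label{eq:symbol}
\int_0^ab^{\zeta-2}\left(1-\frac ba\right)^{-\kappa}db=\mathfrak m(\zeta)a^{\zeta-1},\qquad\mathfrak m(\zeta):=\frac{\Gamma(\zeta-1)\Gamma(1-\kappa)}{\Gamma(\zeta-\kappa)} .
\end{equation}
Let $\zeta=-\beta+i\xi$ with $\beta\geq0$ and $\xi>0$. The product formula for $\Gamma$ gives
\begin{equation}\label{eq:ratio}
\left|\frac{\mathfrak m(\bar\zeta)}{\mathfrak m(\zeta)}\right|^2=\prod_{j\geq0}\left(1-\frac{4\nu\xi}{(j-\beta-\frac12)^2+(\xi+\nu)^2}\right)\leq\exp\left(-\frac{c\,\xi}{1+\xi}\right),
\end{equation}
where $c$ is independent of $\beta$. Thus \eqref{eq:red} favors negative frequencies.

The opposing effect comes from the spiral. The map $z\mapsto z|z|^{-2i\nu}$ is bi--Lipschitz on $\mathbb C$ and sends a line onto $\Sigma$. So each arc of $\Sigma$ has length comparable to its chord. Moreover, $\Im(\bar z\,dz)=-\nu\,d|z|^2$ along $\Sigma$. Comparing the integrals of $\Im(\bar z\,dz)$ over arc and chord, we find
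\begin{equation}\label{eq:chord}
\left|\Im(\bar zz')+\nu(|z'|^2-|z|^2)\right|\lesssim|z-z'|^2,\qquad z,z'\in\Sigma .
\end{equation}
Every dilate of $\Sigma$ is a rotation of $\Sigma$ and satisfies \eqref{eq:chord} with the same constant.

\subsection{Rigidity for the limiting equation}
Fix $\beta\geq0$ and an integer $k\geq2\beta+3$, and put
$$\mathfrak m_\beta(\xi):=(\zeta-1)\zeta\cdots(\zeta+k-2)\,\mathfrak m(\zeta),\qquad\zeta=-\beta+i\xi .$$
This function is smooth on $\R$ and can vanish only at $\xi=-\nu$.

\begin{lemma}\label{lem:rigid}
Let $\Sigma'$ be a rotation of $\Sigma$ and let $F:\R\to\Sigma'$. Suppose that $F^\sharp=e^{\beta\tau}F$ satisfies $\Re\mathfrak m_\beta(D)F^\sharp=0$ and
$$\|F^\sharp\|_{L^2(J)}+h^{-1/2}\|F^\sharp(\cdot+h)-F^\sharp\|_{L^2(J)}\lesssim1$$
for all unit intervals $J$ and all $h\in(0,1]$.
\begin{enumerate}
\item[(a)] If $\beta>0$, then $F=0$.
\item[(b)] If $\beta=0$, then $F(\tau+\cdot)$ converges in $L^2_{\mathrm{loc}}$ to constants $F_\pm$ as $\tau\to\pm\infty$. They lie in the intersection of $\Sigma'$ with a fixed line through $0$. Moreover, $|F_+|>|F_-|$ unless $F$ is constant.
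\end{enumerate}
\end{lemma}

\begin{proof}
By Stirling's formula,
$$M(\xi):=\frac{i\,\overline{\mathfrak m_\beta(-\xi)}}{\sqrt{|\mathfrak m_\beta(\xi)|^2+|\mathfrak m_\beta(-\xi)|^2}}$$
is a symbol of order zero, so $M(D)$ acts on uniformly locally square integrable functions. With $M^*(\xi)=\overline{M(-\xi)}$ we have $|M|^2+|M^*|^2=1$, and the equation says $M^*(D)F^\sharp=M(D)\overline{F^\sharp}$. Consequently,
$$F^\sharp=M(D)g\qquad\text{with the \emph{real} function}\qquad g:=2\Re\overline M(D)F^\sharp .$$

Let $\xi_0=2\nu\beta$. The function $\mc F:=e^{2\kappa\beta\tau}F=e^{-i\xi_0\tau}F^\sharp$ also takes values in $\Sigma'$. For real $\varphi\in C_c^\infty(\R)$ write
$$\mc F_\varphi:=e^{-i\xi_0\tau}M(D)(\varphi g)=\varphi\mc F+\mc C .$$
The commutator $[M(D),\varphi]$ has order $-1$, and its kernel decays rapidly off the diagonal. Thus $\mc C\in H^1$, and its local $H^1$ norms decay rapidly away from the support of $\varphi'$. By \eqref{eq:chord}, as $h\to0$,
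\begin{equation}\label{eq:area}
\int\frac{\sin\xi h}h|\widehat{\mc F_\varphi}|^2d\xi=\frac1h\Im\int\overline{\mc F_\varphi(\tau)}\mc F_\varphi(\tau+h)\,d\tau=-\mc I(\varphi)+o(1)+O\left(\frac1h\|\mc F(\cdot+h)-\mc F\|^2_{L^2(\operatorname{supp}\varphi)}\right),
\end{equation}
where
$$\mc I(\varphi):=-\nu\int(\varphi^2)'|\mc F|^2d\tau-\Im\int(2\varphi\overline{\mc F}+\overline{\mc C})\,\mc C'd\tau .$$
So the left--hand side of \eqref{eq:area} is bounded for $h>0$. Averaging against $Ne^{-Nh}dh$ shows that
$$\int q_N(\xi-\xi_0)|M(\xi)|^2|\widehat{\varphi g}(\xi)|^2d\xi,\qquad q_N(\xi):=N\arctan(\xi/N),$$
is bounded as $N\to\infty$. The function $|\widehat{\varphi g}|$ is even. By \eqref{eq:ratio}, the even part of $-q_N(\xi-\xi_0)|M(\xi)|^2$ is nonnegative, and it converges to
$$\omega(\xi)=\tfrac12\left(\xi_0+\xi\left(|M(-\xi)|^2-|M(\xi)|^2\right)\right)\gtrsim\beta+\frac{\xi^2}{1+|\xi|} .$$
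Fatou's lemma gives $g\in H^{1/2}_{\mathrm{loc}}$, hence $\mc F\in H^{1/2}_{\mathrm{loc}}$. The last term in \eqref{eq:area} is therefore $o(1)$, and we conclude that
\begin{equation}\label{eq:identity}
\int\omega\,|\widehat{\varphi g}|^2d\xi=\mc I(\varphi).
\end{equation}
Now let $\varphi$ equal $1$ on an interval that exhausts $\R$, with two transition layers of fixed shape. Then $\mc I(\varphi)$ stays bounded.

If $\beta>0$, it follows that $g\in L^2$. But then $\mc I(\varphi)\to0$, and $g=0$.

If $\beta=0$, it follows that
$$\mc D:=\int_0^1\|g(\cdot+h)-g\|_{L^2(\R)}^2\frac{dh}{h^2}<\infty .$$
Hence all limit points of $g(\tau+\cdot)$ as $\tau\to\pm\infty$ are real constants $x$, and $M(0)x\in\Sigma'$. Each of the two sets of limit points is connected and countable, so it is a single point $g_\pm$. Put $F_\pm=M(0)g_\pm$. Choose the transition layers to be dilates of length $S$ of a fixed profile. As they move to $\pm\infty$, $\mc C'$ converges near each of them to $g_\pm(M(D)-M(0))\varphi'$, whose $L^1$ norm is $O(\|\varphi''\|_{L^1})=O(S^{-1})$. Letting $S\to\infty$ in \eqref{eq:identity}, we obtain $\mc D\lesssim|F_+|^2-|F_-|^2$.
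\end{proof}

\subsection{Decay of infinite order}

\begin{proposition}\label{prop:flat}
Let $\varepsilon(\tau):=\|\alpha\|_{L^2(\tau,\tau+1)}$. Then $\varepsilon(\tau)=O(e^{-N\tau})$ for every $N$.
\end{proposition}

\begin{proof}
Suppose instead that $\beta:=\sup\{\beta'\geq0:e^{\beta'\tau}\varepsilon\text{ is bounded}\}$ is finite. Fix $k\geq2\beta+3$ and $\delta=\frac1{100}$.

\emph{Step 1: choice of scales.} Let $G=e^{\beta\tau}\varepsilon$. For each $j$, $Ge^{-\tau/j}$ tends to $0$ and $Ge^{\tau/j}$ is unbounded. Choose a point $\bar\tau$ at which $Ge^{\tau/j}$ exceeds its maximum over $[0,j]$. Let $\tau_j$ maximize $Ge^{-|\tau-\bar\tau|/j}$ if $\beta>0$, and $Ge^{-(\bar\tau-\tau)_+/j}$ if $\beta=0$. Then $\tau_j>j$, so $\varepsilon_j:=\varepsilon(\tau_j)\to0$. Let $\tau_j'=\tau_j$ if $\beta>0$, and let $\tau_j'\geq\tau_j$ be arbitrary if $\beta=0$. In both cases
\begin{equation}\label{eq:peak}
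\varepsilon(\tau_j'+\tau)\leq\varepsilon_je^{-\beta\tau+|\tau|/j},\qquad\tau\geq-\tau_j' .
\end{equation}
In particular, $a_j:=e^{-\tau_j'}$ satisfies $a_j^{\beta+1}=o(\varepsilon_j)$.

\emph{Step 2: a linear bound for $U$.} Let $U_k(a)$ and $V(a)$ be the $C^k$ norm and the $L^1$ norm of $z\mapsto\chi(a,az)$ on $[0,1-3\delta]$. They are bounded. Differentiating $p_a=-\sin2\chi/(a-b)$ $k$ times in $b$ and integrating from $a=1$, we get
$$U_{k+1}(a)\lesssim U_k(a)+a^k+\int_a^1\left(\frac a{a'}\right)^kU_k(a')\frac{da'}{a'} .$$
We insert $U_k\leq\eta U_{k+1}+C_\eta V$ with $\eta$ small and apply Gronwall's inequality. Together with \eqref{eq:vbound} this gives
$$U(a)\lesssim a^{k-1}+V(a)+\int_a^1\left(\frac a{a'}\right)^{k-1}V(a')\frac{da'}{a'},\qquad V(a)\lesssim\int_0^1\frac{\alpha(az)}{\sqrt{1-z}}dz .$$
By \eqref{eq:peak} and Minkowski's inequality, $\limsup_j\varepsilon_j^{-1}\|U(\tau_j'+\cdot)\|_{L^2(\tau,\tau+1)}\lesssim e^{-\beta\tau}$ for every $\tau$.

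\emph{Step 3: the limit.} Pass to a subsequence along which the rotated spirals $\varepsilon_j^{-1}\Sigma$ converge to some $\Sigma'$. By Lemma \ref{lem:cone}, the functions $\varepsilon_j^{-1}B(\tau_j'+\cdot)$ are precompact in $L^2_{\mathrm{loc}}$. Each limit $F$ takes values in $\Sigma'$ and satisfies the bounds in Lemma \ref{lem:rigid}. If $\tau_j'=\tau_j$, then $F\neq0$.

Test \eqref{eq:red} against $a_j^{-2}\varepsilon_j^{-1}\varphi^{(k)}(b/a_j)$ with real $\varphi\in C_c^\infty(0,\infty)$. The term $H$ contributes $O(a_j^{k-1}/\varepsilon_j)=o(1)$. By \eqref{eq:E1}, \eqref{eq:E3} and \eqref{eq:peak}, the error contributes at most
$$C\varepsilon_j^{-1}\int_{ca_j}^1\left(\frac{a_j}a\right)^{k-1}\alpha(a)^{4/3}\frac{da}a\lesssim\varepsilon_j^{1/3}.$$
The function $\Phi(a)=\int_0^a(1-b/a)^{-\kappa}\varphi^{(k)}(b)db$ vanishes for small $a$, and all $(a\partial_a)^l\Phi$ are $O(a^{-k})$. So we may pass to the limit and obtain $\Re\int_0^\infty F\,\Phi\,da=0$. By \eqref{eq:symbol} and analytic continuation,
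$$\int_0^\infty a^{-\zeta}\Phi(a)\,da=\mathfrak m_\beta(\xi)\int_0^\infty b^{1-k-\zeta}\varphi(b)\,db,\qquad\zeta=-\beta+i\xi .$$
Since $\varphi$ is arbitrary, this means that $\Re\mathfrak m_\beta(D)F^\sharp=0$. If $\beta>0$, we have a contradiction to Lemma \ref{lem:rigid}(a).

\emph{Step 4: the case $\beta=0$.} Let $\mc S$ be the set of all subsequential limits $F$, for all choices of $\tau_j'\geq\tau_j$. It is closed and bounded in $L^2_{\mathrm{loc}}$, it is invariant under forward translations, and it has a nonzero element. By Lemma \ref{lem:rigid}(b) it contains a nonzero constant, and its nonzero constants are isolated from all other constants. Let $F_*\in\mc S$ be a constant of maximal modulus, obtained along $\tau_j'$. Choose $\eta\in(0,|F_*|)$ smaller than the distance from $F_*$ to all other points in which $\Sigma'$ meets the line of that lemma.

Since $B\to0$, there is a first $\tau_j''>\tau_j'$ with
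$$\|\varepsilon_j^{-1}B(\tau_j''+\cdot)-F_*\|_{L^2(0,1)}=\eta,$$
and $\tau_j''-\tau_j'\to\infty$. A limit $F\in\mc S$ along $\tau_j''$ is not constant and has $F_-=F_*$. Hence $|F_+|>|F_*|$. As $F_+\in\mc S$, this contradicts the choice of $F_*$.
\end{proof}

\subsection{Analytic data}
In this subsection we assume in addition that the data are analytic near $r=T$. By Lemma \ref{lem:higher}, after a rescaling, $v(a,\cdot)$ is real--analytic on $[0,a)$ for all $a\leq1$, and its Taylor coefficients $v_k(a)$ at $b=0$ satisfy $a^{k-1}|v_k(a)|\leq C^{k+1}$. By Proposition \ref{prop:flat}, \eqref{eq:valpha} and interpolation, each $v_k$ vanishes to infinite order at $a=0$.

The letter $L$ denotes quantities of the form $e^{C/\delta}$, where $C$ may change from line to line. We first extend $v(a,\cdot)$ to almost the whole disc $|b|<a$.

\begin{lemma}\label{lem:disc}
Let $0<c_1\leq\rho_0\leq1-\delta$, and set
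$$\rho(a)=\min\{(1-\delta)a,\rho_0\},\qquad W(a)=\frac1a\sum_{k\geq0}|v_k(a)|\rho(a)^k,\qquad d=W(1)+\sup_{a\leq1}a^{-3/2}|v_0(a)| .$$
If $d\leq L^{-1}$, then $W(a)\leq Lda^{1/2}$ and, for every positive half--integer $\beta$,
$$\|\rho^{-\beta}W\|_{L^2}\leq L\left(\rho_0^{-\beta}+\|\rho^{-\beta}v_0/a\|_{L^2}\right).$$
The constant in $L$ may depend on $c_1$, but not on $\beta$.
\end{lemma}

\begin{proof}
Let $u_k=\rho^{k-1}|v_k|$, $u=\sum u_kz^k$ and $G(z)=(1-(1-\delta)z)^{-1}$. Substituting $b=\rho z$ in \eqref{eq:v}, we find
$$(k+1)\rho^k|av_{k+1}'|\leq2\left[G^2\cosh(4Gu)\,u\right]_k .$$
We integrate this from $a=1$ if $k>\beta$, and from $a=0$ if $k<\beta$. For $a<a'$ we have $(\rho(a)/\rho(a'))^{|k-\beta|}\lesssim(a/a')^{1/2}$. Hence Young's inequality shows that $Z_k:=\|\rho^{-\beta}u_k\|$, in either $L^2$ or $L^\infty$, satisfies
$$Z_{k+1}\lesssim\rho_0^{-\beta}u_{k+1}(1)+\frac1{k+1}\left[G^2\cosh(4GS)\,Z\right]_k .$$
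Here $Z=\sum Z_kz^k$, and $S$ is the series $Z$ for $L^\infty$ and $\beta=\frac12$. All coefficients are finite by induction. The partial sums of any given order satisfy
$$Z(z)\lesssim Z_0+\rho_0^{-\beta}W(1)+\int_0^zG^2\cosh(4GS)\,Z\,dz',\qquad0\leq z\leq1 .$$
Now $G\leq\delta^{-1}$ and $\int_0^1G^2=\delta^{-1}$. For $Z=S$, Gronwall's inequality and a continuity argument in $z$ give $S(1)\leq Ld\leq\delta$. Then $\cosh(4GS)\lesssim1$, and Gronwall's inequality gives the $L^2$ bound as well.
\end{proof}

Let $C_*$ be a large constant, to be fixed below, and put $\mu=e^{-C_*/\delta}$. The constants in $L$ will not depend on $C_*$. We say that $\mc P(R,\delta)$ holds if
$$\int_0^R\alpha(a)^2\left(\frac Ra\right)^2\frac{da}a\leq\mu^2\qquad\text{and}\qquad\sum_{k\geq0}|v_k(R)|\big((1-2\delta)R\big)^k\leq\mu R .$$

\begin{proposition}\label{prop:step}
If $C_*$ is large enough, then there is a $C'$ such that for all $R\leq1$ and $\delta\leq\frac1{100}$, $\mc P(R,\delta)$ implies $\mc P(R',\delta/2)$ for some $R'\in[e^{-2C'\delta}R,R]$.
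\end{proposition}

\begin{proof}
We rescale so that $R=1$. Choose a half--integer $\beta\in[\delta^{-2},\delta^{-2}+1]$. Then $e^{C\delta\beta}$ and all fixed powers of $\beta$ are bounded by $L$. By Proposition \ref{prop:flat},
$$\mc X:=\|e^{\beta\tau}\alpha\|_{L^2(0,\infty)}<\infty .$$
We claim that $\mc X\leq\theta^{-1}$, where $\theta=\mu^c$ with a small fixed $c$. Suppose that $\mc X>\theta^{-1}$.

\emph{Step 1: the constraint.} We apply Lemma \ref{lem:disc} with $\rho_0=1-2\delta$. By \eqref{eq:valpha} we have $d\lesssim\mu^{1/2}$ and $\|e^{\beta\tau}v_0/a\|_{L^2}\lesssim\mc X$. With Cauchy's estimates we obtain
\begin{equation}\label{eq:W}
W\leq L\mu^{1/2}a^{1/2},\qquad\|e^{\beta\tau}W\|_{L^2}\leq L(1+\mc X),\qquad U\leq LW .
\end{equation}
Put $\mc F=\mc X^{-1}e^{2\kappa\beta\tau}B\,1_{\tau>0}$ and $\Sigma'=\mc X^{-1}\Sigma$. We cover $\{\tau\geq30\delta\}$ by intervals $I$ as in Lemma \ref{lem:cone}. On each of them $\epsilon_I:=\|\alpha\|_{L^2(I^*)}+\|U\|_{L^2(I^*)}\leq L\mu^{1/2}$. The squares of the $\epsilon_I$, weighted by $e^{2\beta\tau}$, sum to at most $L\mc X^2$. For $\tau\leq31\delta$ we simply use $\mc X^{-1}e^{\beta\tau}\alpha\leq L\theta$. For large $C_*$ this gives
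\begin{equation}\label{eq:F}
L^{-1}\leq\|\mc F\|_{L^2}\lesssim1,\qquad\|\dist(\mc F,\Sigma')\|_{L^2}\leq L\theta,\qquad\|\mc F(\cdot+h)-\mc F\|_{L^2}\leq L(h^{1/2}+\theta).
\end{equation}

\emph{Step 2: the equation.} Let $\tilde B(\zeta)=\int_0^1a^{\zeta-1}B(a)da$, which is an entire function. For $\Re\zeta>1$, \eqref{eq:red} and \eqref{eq:symbol} give
\begin{equation}\label{eq:mellin}
\mathfrak m(\zeta)\tilde B(\zeta)+\overline{\mathfrak m(\bar\zeta)\tilde B(\bar\zeta)}=\int_0^1b^{\zeta-2}H(b)\,db-\int_0^1\int_0^ab^{\zeta-2}\mc E_a(b)\,db\,da .
\end{equation}
Formula \eqref{eq:E2}, with the middle integral taken along a segment, extends $\mc E_a$ holomorphically to $|b|<(1-3\delta)a$. In its first two integrals $|X|\geq1$ and $\Re X>0$. So by \eqref{eq:moment} the extension is bounded by $L(\alpha^{4/3}+W^3)$. Let $e_k$ be its Taylor coefficients and let $b_2=(1-4\delta)a$. Then
$$\int_0^ab^{\zeta-2}\mc E_a\,db=\sum_{k\geq0}\frac{e_kb_2^{\zeta-1+k}}{\zeta-1+k}+\int_{b_2}^ab^{\zeta-2}\mc E_a\,db .$$
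The right--hand side is holomorphic for $\Im\zeta>0$. By Cauchy's estimates and \eqref{eq:E1}, it is bounded by $La^{-\beta-1}(\alpha^{4/3}+W^3)$ if $-\beta\leq\Re\zeta\leq2$ and $\Im\zeta\geq1$. Moreover, by $\mc P(1,\delta)$ and \eqref{eq:W},
$$\int_0^1a^{-\beta-1}(\alpha^{4/3}+W^3)\,da\leq L\mc X\left(\|\alpha^{1/3}\|_{L^2}+\|W^2\|_{L^2}\right)\leq L\mu^{1/3}\mc X .$$
In the same way, $H$ is holomorphic and bounded by $L$ for $|b|<1-3\delta$, and its contribution is at most $L\leq L\theta\mc X$.

We may therefore continue \eqref{eq:mellin} to $\zeta=-\beta+i(\xi+\xi_0)$, where $\xi_0=2\nu\beta$ and $\xi\geq-1$. There $\Im\zeta\geq\beta$, so $|\mathfrak m(\zeta)|\gtrsim|\zeta|^{-1/2}$ by Stirling's formula. In view of \eqref{eq:ratio}, there is an absolute constant $\gamma<1$ such that
\begin{equation}\label{eq:reflect}
|\hat{\mc F}(\xi)|\leq\gamma\,|\hat{\mc F}(-\xi-2\xi_0)|+L\theta(2+\xi)^{1/2},\qquad\xi\geq-1 .
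\end{equation}

\emph{Step 3: the contradiction.} Let $\Xi=\theta^{-1/4}$, which exceeds $2\xi_0+2$ for large $C_*$. Consider the measure $d\pi=|\hat{\mc F}|^21_{|\xi+\xi_0|\leq\Xi}\,d\xi$. By \eqref{eq:F}, $\int_{|\xi|>x}|\hat{\mc F}|^2\leq L/x$ for $1\leq x\leq\theta^{-2}$. Hence the truncation discards mass at most $L/\Xi$, and $\int|\xi|d\pi\leq L\log\Xi$. We apply \eqref{eq:chord} to points of $\Sigma'$ nearest to $\mc F(\tau)$ and $\mc F(\tau+h)$, and integrate in $\tau$. The terms containing $\nu$ cancel. Using \eqref{eq:F} and Plancherel's theorem, we obtain for all $h>0$
$$\left|\int\sin(\xi h)\,d\pi\right|\leq C\int(1-\cos\xi h)\,d\pi+L\min\{\Xi^{-1},h\log\Xi\}.$$
We integrate this against $h^{-1-2\sigma}dh$ with $0<\sigma<\frac12$. The quotient
$$o_\sigma:=\int_0^\infty\frac{1-\cos h}{h^{1+2\sigma}}dh\ \Big/\int_0^\infty\frac{\sin h}{h^{1+2\sigma}}dh$$
tends to $0$ as $\sigma\to\frac12$. With $\pi_\pm=\int_{\pm\xi>0}|\xi|^{2\sigma}d\pi$ we get
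$$|\pi_+-\pi_-|\leq Co_\sigma(\pi_++\pi_-)+C_\sigma L\,\Xi^{2\sigma-1}\log\Xi .$$
On the other hand, the reflection $\xi\mapsto-\xi-2\xi_0$ preserves the truncation and increases $|\xi|$ for $\xi>0$. So \eqref{eq:reflect} gives $\pi_+^{1/2}\leq\gamma\pi_-^{1/2}+L\theta\,\Xi^2$. We fix $\sigma$ close to $\frac12$, independently of $\delta$, and conclude that $\pi_++\pi_-\leq L\theta^c$. The mass of $|\xi|\leq1$ is bounded by $2\pi_-+L\theta^2$, again by \eqref{eq:reflect}. Altogether $\|\mc F\|_{L^2}^2\leq L\theta^c$. For large $C_*$ this contradicts \eqref{eq:F}.

\emph{Step 4: conclusion.} We have shown $\mc X\leq\theta^{-1}$, and $C_*$ is now fixed. By \eqref{eq:W}, there is a $\tau'\in[C'\delta,2C'\delta]$ such that $R'=e^{-\tau'}$ satisfies
$$W(R')\leq L\theta^{-1}e^{-C'/\delta},\qquad\int_0^{R'}\alpha^2\left(\frac{R'}a\right)^2\frac{da}a\leq\theta^{-2}e^{-2C'/\delta}.$$
For large $C'$ these quantities are at most $\mu^2$ and $\mu^4$, respectively, and $\rho(R')=(1-\delta)R'$. This is $\mc P(R',\delta/2)$.
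\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The two alternatives clearly exclude each other. Suppose that (i) fails, so that \eqref{eq:II} holds. Proposition \ref{prop:flat} and \eqref{eq:valpha} give $|v|\leq C_Na^N$ for all $N$. Since $r|\cos\psi|\leq|v|$ and $a\leq2(T-t)$, we obtain $r|\cos\psi|\leq C_N(T-t)^N$. For $N\geq2$ and $t$ close to $T$, it follows that $|\psi|\geq1$ at $r=2C_N(T-t)^N$. Hence $K(t)\geq(2C_N)^{-1}(T-t)^{-N}$. This proves (ii).

Now suppose in addition that the data are analytic near $r=T$, and let $\delta=\frac1{100}$. Recall that $a^{k-1}|v_k(a)|\leq C^{k+1}$ and that each $v_k$ vanishes to infinite order. Fix $\rho_0=c_1\leq\min\{\frac12,\frac1{2C}\}$, and rescale a small number $R_0$ to $1$. By dominated convergence, the quantity $d$ in Lemma \ref{lem:disc} tends to $0$ with $R_0$. That lemma and Proposition \ref{prop:flat} show that $\mc P(c_1R_0,\delta)$ holds if $R_0$ is small enough.

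Iterating Proposition \ref{prop:step}, we obtain $\mc P(R_j,2^{-j}\delta)$ for a sequence with
$$R_j\geq R_\infty:=e^{-4C'\delta}c_1R_0>0 .$$
Since the corresponding numbers $\mu$ tend to $0$, it follows that $\alpha=0$ on $(0,R_\infty)$. This is impossible, because $\alpha>0$. Hence (i) holds for such data. \qed

\end{document}
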